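# Collision of curved kinks for the sine-Gordon equation in the sharp interface limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the equation $\varepsilon^2\Box u+\sin u=0$ in dimension $1+n$, $n\ge2$, as $\varepsilon\to0$. A curved kink is known to follow a timelike minimal hypersurface while that hypersurface is smooth and embedded. We continue this description through the collision of two kinks. If two timelike minimal hypersurfaces cross along a spacelike acausal set, then for all sufficiently well-prepared data the kinks pass through each other, and the stress-energy tensor converges to the sum of the two Nambu–Goto tensors. For $n=2,3$, the energy left away from the kinks is $O(\varepsilon^{2-\beta})$ for every $\beta>0$. No symmetry and no smallness of the speeds is assumed.

## 1. Introduction

For $n\ge2$ and small $\varepsilon>0$, we consider the sine-Gordon equation
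$$\varepsilon^2\Box u+\sin u=0,\qquad \Box=\partial_t^2-\Delta_x,\qquad (t,x)\in\mathbb R\times\mathbb R^n.\tag{1.1}$$
Let $\mathsf g=\langle\cdot,\cdot\rangle$ be the Minkowski metric of signature $(-,+,\dots,+)$, and let $\nabla$ be its gradient. The stress-energy tensor
$$\mathcal T_\varepsilon=\varepsilon\nabla u\otimes\nabla u-\Big(\frac\varepsilon2\langle\nabla u,\nabla u\rangle+\frac{1-\cos u}{\varepsilon}\Big)\mathsf g$$
is divergence free, and $e_\varepsilon=\mathcal T_\varepsilon^{00}$ is the energy density. The kink is
$$H(s)=4\arctan e^s,\qquad H'=\sqrt{2(1-\cos H)}=2\operatorname{sech}s,\qquad \int_{\mathbb R}H'^2=8.$$
If $\langle\nu,\nu\rangle=1$, then $H(\langle\nu,(t,x)\rangle/\varepsilon)$ solves (1.1) and describes a flat moving wall.

Neu [15] derived formally that curved kinks of semilinear wave equations sweep out timelike minimal hypersurfaces. Jerrard [11] proved this by weighted energy estimates, which were extended in [9, 7]. Del Pino, Jerrard and Musso [6] constructed such solutions to every order in $\varepsilon$ and proved their stability under perturbations of size $\varepsilon^M$. All these theorems require an embedded hypersurface, so they stop when two pieces of interface first touch. The result of Bellettini, Novaga and Orlandi [1] allows singularities, but it is conditional on properties of the limit.

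On the line, sine-Gordon kinks collide elastically [10], and the two-solitons are stable [14]. The integrable structure behind these facts is not available for $n\ge2$. Christiansen, Olsen and Lomdahl [5, 4] studied collisions of ring-shaped kinks numerically and found that concentric rings survive. On the other hand, the simulations of Braden, Bond and Mersini-Houghton [2] show that repeated collisions can amplify non-planar fluctuations until the walls are destroyed. For the elliptic sine-Gordon equation on surfaces, Chodosh and Mantoulidis [3] proved that limit interfaces of bounded index are immersed geodesics.

Our objective is to prove that two curved kinks of (1.1) cross each other. To our knowledge, this is the first unconditional sharp interface limit for a semilinear wave equation that passes through a collision of curved interfaces.

### 1.1. Main results

**Definition 1.1.** Let $T>0$ and let $\mathcal I\supset[0,T]$ be an open interval. A *wall* is a bounded, smooth, properly embedded timelike hypersurface $\Gamma\subset\mathcal I\times\mathbb R^n$ of zero Minkowski mean curvature, which is the common boundary of an open set $O$ and of its exterior. We write $\nu$ for the unit normal pointing into $O$ and $dA$ for the Minkowski area measure.

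Either side may be chosen as $O$. Hence both kink–kink and kink–antikink collisions are included below.

**Definition 1.2.** Two walls $\Gamma_1,\Gamma_2$ form a *spacelike collision* if they are disjoint at $t=0$ and $S=\Gamma_1\cap\Gamma_2\cap\{0\le t\le T\}$ satisfies:

- **(H1)** $|\langle\nu_1,\nu_2\rangle|>1$ on $S$. Equivalently, the intersection is transversal and spacelike.
- **(H2)** $|t-t'|<|x-x'|$ for any two distinct points $(t,x),(t',x')\in S$.

We fix smooth functions $z_j$ that are positive in $O_j$ and negative in its exterior. For some small $\delta_0>0$, we require that $|z_j|\le2\delta_0\le 1$, that $z_j=\pm2\delta_0$ outside a tubular neighborhood of $\Gamma_j$, and that $z_j$ is the signed Minkowski distance to $\Gamma_j$ where $|z_j|\le\delta_0$. Set
$$\rho=|z_1|+|z_2|,\qquad \mu_n=\min\Big\{2,\frac{n+1}{n-1}\Big\}.$$
In Section 2 we associate with each wall separately an approximate solution $u_j=H(z_j/\varepsilon)+O(\varepsilon)$. We put $U_\varepsilon=u_1+u_2$.

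**Theorem 1.3.** *Let $\Gamma_1,\Gamma_2$ form a spacelike collision and let $0<T_0<T$. There is $M>0$ such that any solutions $u_\varepsilon$ of (1.1) with*
$$\big\|\big(u_\varepsilon-U_\varepsilon,\ \partial_t(u_\varepsilon-U_\varepsilon)\big)(0)\big\|_{H^1\times L^2}\le\varepsilon^M\tag{1.2}$$
*have the following properties as $\varepsilon\to0$.*

1. *$u_\varepsilon\to2\pi(\mathbf 1_{O_1}+\mathbf 1_{O_2})$ in $C([0,T_0];L^1_{loc}(\mathbb R^n))$.*
2. *$\mathcal T_\varepsilon\to8\sum_{j}(\nu_j\otimes\nu_j-\mathsf g)\,dA_j$ in distributions on $(0,T_0)\times\mathbb R^n$.*
3. *For all $\beta,r>0$ and all sufficiently small $\varepsilon$,*
$$\sup_{0\le t\le T_0}\int_{\{\rho(t,\cdot)\ge r\}}\min(z_1^2,z_2^2)\,e_\varepsilon\,dx\le C_{\beta,r}\,\varepsilon^{\mu_n-\beta}.$$
4. *For every $P\in S\cap\{t\le T_0\}$, the functions $u_\varepsilon(P+\varepsilon\,\cdot)$ converge in $H^1_{loc}(\mathbb R^{1+n})$ to an exact planar two-soliton, namely the one of Lemma 2.3.*

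**Corollary 1.4.** *Suppose that two walls first touch at a time $t_0\in(0,T)$, and that their normal velocity vectors differ at every point of contact. Then the conclusions of Theorem 1.3 hold for some $T_0>t_0$.*

**Remark 1.** For $n=2,3$ the exponent in (3) is optimal up to $\beta$, because the integral is of order $\varepsilon^2$ at $t=0$.

**Remark 2.** An expanding sphere that meets a concentric shrinking sphere satisfies (H1) and (H2), and so do all nearby pairs of walls. In this case the theorem describes the complete passage of one wall through the other.

**Remark 3.** As in [6], the data are prepared to high order. We make no claim about timelike intersections, or about a second collision in the causal future of the first.

### 1.2. Organization of the manuscript

Section 2 contains the construction of $U_\varepsilon$ and the local model of the collision. Section 3 contains two energy identities and two lemmas on regions of small energy.

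As in the work of Martel and Merle [12], we treat the approach, the collision and the separation by different arguments. In Section 4 we prove a linear estimate that loses only a fixed power of $\varepsilon$. Since $U_\varepsilon$ is accurate to all orders, this controls the solution until its distance to $S$ is $\varepsilon^{1-\kappa}$, for any small $\kappa>0$. We then cross $S$ by comparison with the two-soliton, at the cost of an excess energy $\varepsilon^{2-C\kappa}$.

After the collision, an unspecified power loss is no longer affordable. In Section 5 we show that the excess grows at most like $\Lambda^{1+\beta}$ when the distance to $S$ is multiplied by $\Lambda$. It grows only like $\Lambda^{\beta}$ while the radiation has small amplitude. Iterating this estimate proves Theorem 1.3. Two elementary proofs are left to Appendix A.

### 1.3. Notation

We usually omit the index $\varepsilon$, and we always assume that $\varepsilon$ is small. The symbol $|\cdot|$ is the Euclidean norm, and $\approx$ denotes a two-sided bound. For a vector field $X$ and a tensor $Q$ we write $X\phi=\langle X,\nabla\phi\rangle$, $(QX)^\mu=Q^{\mu\nu}X_\nu$ and $Q:\nabla X=Q^{\mu\nu}\partial_\mu X_\nu$. Set
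$$a=\sqrt\varepsilon\,\nabla u,\qquad b=\sqrt{2(1-\cos u)/\varepsilon},\qquad \Phi=\int_0^u2|\sin(s/2)|\,ds.$$
Then $\nabla\Phi=ba$ and $e_\varepsilon=\frac12(|a|^2+b^2)$. By minimality,
$$\langle\nabla z_j,\nabla z_j\rangle=1,\qquad|\Box z_j|\le C|z_j|\qquad\text{where }|z_j|\le\delta_0.\tag{1.3}$$
We fix a smooth even cutoff $0\le\chi\le1$, equal to $1$ on $[-\frac18,\frac18]$ and supported in $(-\frac14,\frac14)$.

Since the sine is globally Lipschitz, (1.1) is globally well posed in $(2\pi k+H^1)\times L^2$, with propagation speed one. The energy identities below hold for such solutions by approximation with smooth solutions of the inhomogeneous linear wave equation.

## 2. Approximate solutions

### 2.1. Applications of the Fredholm alternative

The construction in this subsection is that of [6, Section 2]. The same order-by-order scheme was applied to two colliding kinks on the line in [13].

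Fix a wall $\Gamma$ and let $\mathcal L=-\partial_s^2+\cos H$. Let $\mathcal S$ be the space of smooth functions of $(Y,s)\in\Gamma\times\mathbb R$ whose derivatives of all orders are $O(e^{-\theta|s|})$ for every $\theta<1$, locally uniformly in $Y$.

**Lemma 2.1.** *If $F\in\mathcal S$ and $\int FH'\,ds=0$, then $\mathcal Lv=F$ has a solution $v\in\mathcal S$.*

*Proof.* Take
$$v(s)=-H'(s)\int_0^sH'(\sigma)^{-2}\int_{-\infty}^\sigma FH'\,ds'\,d\sigma.$$
By orthogonality, the inner integral is $O(e^{-(1+\theta)|\sigma|})$ at both ends. This gives the decay of $v$ and of its derivatives. ∎

**Proposition 2.2.** *There are smooth functions $u_j,h_j$ on $[0,T]\times\mathbb R^n$ such that $u_j=2\pi\mathbf 1_{O_j}$ where $|z_j|\ge\delta_0$ and, with $s_j=z_j/\varepsilon-h_j$,*
$$\|h_j\|_{C^2}\le C\varepsilon,\qquad|u_j-H(s_j)|+\varepsilon|\nabla(u_j-H(s_j))|\le C\varepsilon^2e^{-|z_j|/(2\varepsilon)}.\tag{2.1}$$
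*Moreover, $|\varepsilon^2\Box u_j+\sin u_j|\le C_N\varepsilon^N$ for every $N$.*

*Proof.* In the Fermi coordinates $Y+z\nu(Y)$ we have $-\Box=\partial_z^2+K(Y,z)\partial_z+\Delta_z$. Here $\Delta_z$ is the Lorentzian Laplace–Beltrami operator of the level set of $z$, and $K=K_1(Y)z+O(z^2)$ by minimality. We look for formal series
$$u=v(Y,s),\qquad s=\frac z\varepsilon-h(Y),\qquad v=H(s)+\sum_{k\ge2}\varepsilon^kv_k,\qquad h=\sum_{k\ge1}\varepsilon^kh^{(k)}.$$
The equation becomes
$$-v_{ss}+\sin v-\varepsilon K(Y,\varepsilon(s+h))v_s-\varepsilon^2\Delta^hv=0.$$
The operator $\Delta^h$ is obtained from $\Delta_z$ by putting $z=\varepsilon(s+h)$ in its coefficients and replacing each tangential derivative $\partial_i$ by $\partial_i-(\partial_ih)\partial_s$.

The terms of order $0$ and $1$ vanish. With $h^{(0)}=0$, the term of order $k\ge2$ reads
$$\mathcal Lv_k+\big(\Delta_0h^{(k-2)}-K_1h^{(k-2)}\big)H'=F_k,$$
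where $F_k\in\mathcal S$ depends only on the $v_i$ with $i\le k-2$ and the $h^{(i)}$ with $i\le k-3$. The function $F_2=K_1sH'$ is orthogonal to $H'$. For $k\ge3$, we define $h^{(k-2)}$ by the linear wave equation
$$\Delta_0h^{(k-2)}-K_1h^{(k-2)}=\frac18\int F_kH'\,ds$$
on $\Gamma$, with zero Cauchy data at $t=0$. Lemma 2.1 then gives $v_k$.

Truncate both series at order $N$. By Taylor's formula the residual is $O_N(\varepsilon^{N+1})$ for $|z|\le\delta_0$. Set
$$u_j=2\pi\mathbf 1_{O_j}+\chi(z_j/\delta_0)(v-2\pi\mathbf 1_{O_j}),\qquad h_j=\chi(z_j/(2\delta_0))\,h.$$
The cutoffs produce exponentially small errors. Hence, for $\varepsilon\le\varepsilon_N$, the residual is at most $\varepsilon^N$ and (2.1) holds with a constant independent of $N$. Finally, let $N=N(\varepsilon)\to\infty$ slowly enough that $\varepsilon\le\varepsilon_{N(\varepsilon)}$. ∎

By (2.1), the residual of $U=u_1+u_2$ has bounded support and satisfies
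$$|\varepsilon^2\Box U+\sin U|\le C_N\varepsilon^N+Ce^{-\rho/(4\varepsilon)}.\tag{2.2}$$

### 2.2. The local model of the collision

Let $P\in S$. By (H1), the normal plane of $S$ at $P$ is Lorentzian. It meets $T_P\Gamma_j$ in a line spanned by a future unit timelike vector $\mathbf e_j$, and $\mathbf e_1\ne\mathbf e_2$.

Choose a Lorentz map $L_P$, locally smooth in $P$, that sends $\partial_t$ to a positive multiple of $\mathbf e_1+\mathbf e_2$ and the $(t,x_1)$-plane to the normal plane. Put
$$A_{P,\lambda}(Z)=P+\lambda L_PZ.$$
On bounded sets we have
$$\lambda^{-1}z_j\circ A_{P,\lambda}=\ell_j+O(\lambda)\ \text{ in }C^2,\qquad \ell_j=\pm\frac{x_1-(-1)^jc_Pt}{\sqrt{1-c_P^2}},\tag{2.3}$$
where $c_P$ stays in a compact subset of $(0,1)$. The function $u\circ A_{P,\lambda}$ solves (1.1) with parameter $\tilde\varepsilon=\varepsilon/\lambda$.

**Lemma 2.3.** *There is a smooth solution $G_P(t,x_1)$ of $\Box G+\sin G=0$, and there are constants $\theta_j^\pm$ with $\theta_j^-=0$, such that*
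$$G_P=H(\ell_1+\theta_1^\pm)+H(\ell_2+\theta_2^\pm)+O(e^{-c|t|})\quad\text{in }C^1,\qquad\text{for }\pm t>0.$$
*All bounds are uniform in $P$.*

This is the classical two-soliton. Its formula and the proof are in Appendix A.

## 3. Auxiliary estimates

For a vector $p$ and a number $m\ge0$, let
$$Q[p,m]=p\otimes p-\tfrac12(\langle p,p\rangle+m)\mathsf g.$$

**Lemma 3.1.** *Let $X$ be future directed, with $\langle X,X\rangle\le-1$ and $|X|\le C$. Then $J=-Q[p,m]X$ is future causal or zero, and $J^0\approx|p|^2+m$.*

*Proof.* A bounded Lorentz map reduces the claim to $X=\partial_t$. In that case $J^0=\frac12(|p|^2+m)$ and $J^i=p^0p^i$. ∎

Off $S$, define $\zeta_1=\chi(z_1/z_2)$, $\zeta_2=\chi(z_2/z_1)$ and
$$X_*=\partial_t-\sum_j\zeta_j\langle\partial_t,\nabla z_j\rangle\nabla z_j.$$
The $\zeta_j$ have disjoint supports, on which (1.3) holds. Therefore $X_*$ satisfies the hypotheses of Lemma 3.1, and
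$$|\nabla X_*|\le C/\rho,\qquad X_*z_j=0\ \text{ where }|z_j|\le\rho/9.\tag{3.1}$$

The next lemma is a spacetime version of the ground state substitution.

**Lemma 3.2.** *Consider an open set on which $\rho\ge27\varepsilon|\log\varepsilon|$ and $|U-H(s_1)-H(s_2)|\le C\varepsilon^2$. Suppose that $\varepsilon^2\Box\phi+(\cos U)\phi=F$ there, and put*
$$w=\varepsilon^2+\operatorname{sech}s_1+\operatorname{sech}s_2,\qquad p=\nabla\phi-\phi\nabla\log w,\qquad J=-Q[p,\phi^2/w]X_*.$$
*Then $c\varepsilon^2(|\nabla\phi|^2+\phi^2)\le J^0\le C\varepsilon^{-2}(|\nabla\phi|^2+\phi^2)$ and*
$$|\operatorname{div}J|\le C\big(|\log\varepsilon|+\rho^{-1}\big)J^0+C\varepsilon^{-2}|F|\sqrt{J^0}.\tag{3.2}$$
*The same holds if the $z_j$ are replaced by translates of the $\ell_j$ and $h_j=0$.*

*Proof.* The first claim follows from $\varepsilon^2\le w\le3$ and $|\nabla\log w|\le C/\varepsilon$.

Write $B=\nabla\log w$. We have
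$$\partial_\mu p_\nu-\partial_\nu p_\mu=B_\mu p_\nu-B_\nu p_\mu,\qquad\operatorname{div}p+\langle B,p\rangle=-\Box\phi+\phi\,\Box w/w.$$
These identities give
$$\operatorname{div}J=-Q:\nabla X_*+\Big(\langle p,p\rangle+\frac{\phi^2}{2w}\Big)\frac{X_*w}{w}+\frac1{\varepsilon^2}\Big(F-\frac{\varepsilon^2\Box w+w\cos U-\varepsilon^2}{w}\,\phi\Big)\langle p,X_*\rangle.$$
It therefore suffices to prove
$$|X_*w|\le Cw,\qquad|\varepsilon^2\Box w+w\cos U-\varepsilon^2|\le C\varepsilon^2|\log\varepsilon|\,w.\tag{3.3}$$

Let $w_j=\operatorname{sech}s_j$. Where $|z_j|\le\rho/9$ we have $X_*s_j=O(\varepsilon)$, and elsewhere $w_j\le C\varepsilon^3$. This proves the first inequality.

Next, (1.3), (2.1) and $\mathcal L\operatorname{sech}=0$ give
$$|\varepsilon^2\Box w_j+w_j\cos H(s_j)|\le C\varepsilon^2(1+|s_j|)w_j+\varepsilon^4\le C\varepsilon^2|\log\varepsilon|\,w.$$
We also have
$$|\cos U-\cos H(s_j)|\,w_j\le C\varepsilon^2w_j+Cw_1w_2,\qquad w_1w_2\le Ce^{-\rho/\varepsilon}\le\varepsilon^4,\qquad|\cos U-1|\le Cw.$$
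Adding these bounds proves the second inequality in (3.3). ∎

The following identity is a Lorentzian form of the relative entropy of Fischer, Laux and Simon [8]. It plays the role of the weighted energy in [11].

**Lemma 3.3.** *Let $u$ solve (1.1), let $\psi\in C^1(\mathbb R;[0,1])$, and let $\xi=\sum_j\psi(z_j)\nabla z_j$. Let $X$ be a $C^1$ vector field as in Lemma 3.1. On an open set, suppose that the functions $\psi(z_j)$ have disjoint supports, and that (1.3) and $Xz_j=0$ hold on the support of $\psi(z_j)$. Put*
$$p=a-b\xi,\qquad Q=Q\big[p,(1-\langle\xi,\xi\rangle)b^2\big],\qquad J=-QX.$$
*Then $X\Phi=b\langle p,X\rangle$ and*
$$\operatorname{div}J=-Q:\nabla X+(\operatorname{div}\xi)\,X\Phi.\tag{3.4}$$

*Proof.* Since $\langle\xi,X\rangle=0$, the formula for $X\Phi$ holds and $J=-\mathcal TX+(X\Phi)\xi-(\xi\Phi)X$. Hence
$$\operatorname{div}J=-\mathcal T:\nabla X+(\operatorname{div}\xi)X\Phi-(\operatorname{div}X)\xi\Phi+b\langle\nabla_\xi X-\nabla_X\xi,a\rangle.$$
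Insert $\mathcal T=Q+b\,\xi\otimes a+b\,p\otimes\xi-(\xi\Phi)\mathsf g$. The difference between the two sides of (3.4) becomes
$$-b\langle\nabla_pX,\xi\rangle-b\langle\nabla_X\xi,a\rangle.$$
Because $\xi$ is a gradient orthogonal to $X$, we have $\langle\nabla_pX,\xi\rangle=-\langle\nabla_X\xi,p\rangle$. The difference thus equals $-\frac12b^2X\langle\xi,\xi\rangle=0$. ∎

**Lemma 3.4.** *Let $\Omega\subset\mathbb R^{1+n}$ be a bounded convex domain and $e=\int_\Omega(|a|^2+b^2)$. There is $k\in8\mathbb Z$ such that*
$$\int_\Omega|\Phi-k|\le C_\Omega(\varepsilon+e^{1/n})\,e.$$

*Proof.* Since $\int_\Omega|\nabla\Phi|\le e$, the Sobolev–Poincaré inequality gives $k_0\in\mathbb R$ with $\int_\Omega|\Phi-k_0|^{1+1/n}\le Ce^{1+1/n}$. Let $k$ be a point of $8\mathbb Z$ nearest to $k_0$.

Where $|\Phi-k|\le5$, we have $|\Phi-k|\le2\operatorname{dist}(\Phi,8\mathbb Z)\le C(1-\cos u)\le C\varepsilon b^2$. Elsewhere $|\Phi-k_0|\ge1$, so $|\Phi-k|\le5|\Phi-k_0|^{1+1/n}$. ∎

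**Lemma 3.5.** *Let $u$ solve (1.1), let $\Omega$ be a bounded convex set, and let $\Omega_\varepsilon$ be its $\varepsilon$-neighborhood. Suppose that $\int(|a|^2+b^2)\,dx\le\tau\varepsilon^{n-1}$ on every time slice of $\Omega_\varepsilon$, with $\tau\le\tau_0(n)$. Then every Lipschitz function $\Theta$ supported in $\Omega$ satisfies*
$$\Big|\int\Theta\,(\langle a,a\rangle+b^2)\Big|\le C\big(\varepsilon\|\nabla\Theta\|_\infty+\tau^{1/n}\|\Theta\|_\infty\big)\int_{\Omega_\varepsilon}(|a|^2+b^2).$$

*Proof.* By scaling we may take $\varepsilon=1$. For a unit ball $B\subset\mathbb R^{1+n}$ centered in $\Omega$, put $e_B=\int_B(|a|^2+b^2)\le2\tau$.

Poincaré's inequality and $\operatorname{dist}(u,2\pi\mathbb Z)\le Cb$ give $k\in\mathbb Z$ with $\|u-2\pi k\|^2_{H^1(B)}\le Ce_B$. For small $\tau$, the integers of two balls whose centers are within distance $\frac12$ agree. Hence $k$ is independent of $B$, and we may assume $k=0$. Sobolev's inequality yields
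$$\int_B|u\sin u-b^2|\le C\int_B|u|^{2+2/n}\le C\tau^{1/n}e_B.$$
Now test the identity $\operatorname{div}(u\nabla u)=\langle a,a\rangle+u\sin u$ with $\Theta$, and sum over a covering of $\Omega$ with bounded overlap. ∎

## 4. The solution before and during the collision

From now on $u$ satisfies (1.1) and (1.2).

### 4.1. Estimate before the collision

**Proposition 4.1.** *Let $f:\mathbb R^n\to\mathbb R$ have Lipschitz constant less than $1$. Suppose that $0<\inf f\le\sup f<T$ and $S\subset\{t\ge f(x)\}$. If $M$ is large, depending on $f$ and on the walls, then*
$$\|u-U\|_{H^1(\{0<t<(1-\varepsilon\log^2\varepsilon)f(x)\})}\le\varepsilon^{n+3}.$$

*Proof.* The function $\phi=u-U$ solves $\varepsilon^2\Box\phi+(\cos U)\phi=F$, where
$$|F|\le|\varepsilon^2\Box U+\sin U|+2|\phi|^{1+1/n}.$$
For $0\le\sigma\le1-\varepsilon\log^2\varepsilon$, let $\Sigma_\sigma=\{t=\sigma f(x)\}$ and $\|\phi\|_\sigma^2=\int_{\Sigma_\sigma}(|\nabla\phi|^2+\phi^2)\,dx$.

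By transversality, $\rho\ge c(1-\sigma)$ on $\Sigma_\sigma$, so Lemma 3.2 applies. The slices are uniformly spacelike, so the flux of $J$ through $\Sigma_\sigma$ is comparable to $\int_{\Sigma_\sigma}J^0dx$. The integral in $\sigma$ of $|\log\varepsilon|+(1-\sigma)^{-1}$ is $O(|\log\varepsilon|)$. Gronwall's lemma therefore gives
$$\|\phi\|_\sigma\le\varepsilon^{-C_0}\Big(\|\phi\|_0+\sup_{\sigma'\le\sigma}\|F\|_{L^2(\Sigma_{\sigma'})}\Big).\tag{4.1}$$

Let $y(\sigma)=\sup_{\sigma'\le\sigma}\|\phi\|_{\sigma'}$. From (2.2) and $H^1(\mathbb R^n)\subset L^{2+2/n}$ we obtain
$$y\le2\varepsilon^{M-C_0}+C\varepsilon^{-C_0}y^{1+1/n}.$$
If $M>(n+1)C_0$, a continuity argument gives $y\le4\varepsilon^{M-C_0}$. It suffices to take $M\ge(n+1)C_0+n+4$. ∎

**Lemma 4.2.** *Every $P_0\in S\cap\{t<T\}$ has a neighborhood $S_0\subset S$ that is contained in the graph of a function $f$ as in Proposition 4.1, and for which the following holds when $M$ is large. For every $R\ge1$ there is $\lambda_R>0$ such that, for every $\kappa\in(0,1)$ and small $\varepsilon$,*
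$$\|(u-U)\circ A_{P,\lambda}\|_{H^1(\{-4<t<-1,\ |x|<R\})}\le\varepsilon^2\qquad(P\in S_0,\ \varepsilon^{1-\kappa}\le\lambda\le\lambda_R).\tag{4.2}$$

*Proof.* Near $P_0$, the lines $P+\mathbb RL_P\partial_{x_1}$, $P\in S$, sweep out a smooth spacelike hypersurface containing $S$. Its tangent space at $P$ is $L_P\{t=0\}$. Let $\Sigma$ be a small compact neighborhood of $P_0$ in this hypersurface.

There is $k<1$ such that $|t-t'|\le k|x-x'|$ whenever $(t,x)\in\Sigma$ and $(t',x')\in\Sigma\cup S$. For $(t',x')$ near $P_0$, this holds because the hypersurface is spacelike. For the other points it follows from (H2) and compactness, after shrinking $\Sigma$. Hence
$$f(x)=\max\Big\{\tfrac12\min_St,\ \max_{(t',x')\in\Sigma}\big(t'-k|x-x'|\big)\Big\}$$
satisfies the hypotheses of Proposition 4.1, and its graph contains $\Sigma$.

For $P$ near $P_0$ and $\lambda\le\lambda_R$, the map $A_{P,\lambda}$ sends the set in (4.2) into $\{0<t<f(x)-c\lambda\}$. Since $\lambda\gg\varepsilon\log^2\varepsilon$, Proposition 4.1 applies there. The change of variables costs a factor $C\lambda^{-(n+1)/2}$. ∎

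Fix $T_1\in(T_0,T)$. We cover $S\cap\{t\le T_1\}$ by finitely many balls $B(P_0,r_0)$ such that $S\cap B(P_0,2r_0)\subset S_0$. This fixes $M$. Until Section 5.3 we work in one of these neighborhoods $S_0$.

### 4.2. Estimate during the collision

**Proposition 4.3.** *There is $C_1>0$ such that, for small $\kappa>0$, $P\in S_0$ and $\varepsilon^{1-\kappa}\le\lambda\le\varepsilon^{1-2\kappa}$,*
$$\|u\circ A_{P,\lambda}-G_P(\cdot/\tilde\varepsilon)\|_{H^1(\{-1<t<4,\ |x|<10\})}\le\varepsilon^{1-C_1\kappa}.$$

*Proof.* Write $G=G_P(\cdot/\tilde\varepsilon)$, and note that $\varepsilon^{2\kappa}\le\tilde\varepsilon\le\varepsilon^\kappa$. By (4.2), (2.1), (2.3) and Lemma 2.3, there is a time $t_1\in[-2,-1]$ at which the Cauchy data of $u\circ A_{P,\lambda}-G$ have $H^1\times L^2$ norm at most $C\lambda\tilde\varepsilon^{-2}$ on $\{|x|<30\}$.

Cut these data off outside $\{|x|\le20\}$, and let $G+\phi$ be the corresponding global solution. By finite speed of propagation, it coincides with $u\circ A_{P,\lambda}$ on the set in the statement.

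We claim that the equation $\tilde\varepsilon^2\Box\phi+(\cos G)\phi=F$ satisfies (4.1) on the time slices of $[t_1,4]\times\mathbb R^n$, with $\tilde\varepsilon$ in place of $\varepsilon$. Let $K$ be a large constant.

- For $\pm t\ge K\tilde\varepsilon|\log\tilde\varepsilon|$, Lemma 2.3 allows us to apply Lemma 3.2 with $z_j=\ell_j+\tilde\varepsilon\theta_j^\pm$. Here $\rho\ge c|t|$, so the loss is a fixed power of $\tilde\varepsilon$.
- For $|t|\le K\tilde\varepsilon|\log\tilde\varepsilon|$, the energy $\int(|\nabla\phi|^2+\tilde\varepsilon^{-2}\phi^2)\,dx$ has Gronwall rate $C/\tilde\varepsilon$. The loss is $\tilde\varepsilon^{-CK}$.

This proves the claim, with an exponent independent of $\kappa$.

Since $G$ is an exact solution, $|F|\le2|\phi|^{1+1/n}$. The initial size $C\varepsilon^{1-6\kappa}$ is below any prescribed power of $\tilde\varepsilon$ if $\kappa$ is small. The continuity argument of Proposition 4.1 now gives the result. ∎

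## 5. The solution after the collision

Fix a small $\eta>0$, and choose $\delta>0$ with $16\delta\le\eta c_P$ for all $P$. For $|t|\ge1$, the two sets $\{|\ell_j|\le8\delta\}$ are disjoint from each other and from the wedge
$$\mathcal W=\{|x_1|<(1-\eta/2)c_P|t|\}.$$
We define the excess density at scale $\lambda$ by
$$q_\lambda=\begin{cases}|a-b\nabla z_j|^2+z_j^2b^2&\text{where }|z_j|<\delta\lambda,\quad j=1,2,\\ |a|^2+b^2&\text{elsewhere.}\end{cases}$$
We use it only where the two zones $\{|z_j|<\delta\lambda\}$ are disjoint. Let $R^\pm=\{1\le\pm t\le4,\ |x|\le10\}$. For $\Lambda\ge4$, set
$$E(P,\lambda)=\lambda^{-n}\int_{A_{P,\lambda}(R^+)}q_\lambda,\qquad I(P,\lambda)=\lambda^{-n}\int_{A_{P,\lambda}(\{2\le t\le3,\ |x|\le20\Lambda\})}q_\lambda.$$

### 5.1. Growth of the excess between two scales

**Proposition 5.1.** *There are a constant $C_*$, independent of $\eta$ and $\Lambda$, and a constant $C_\eta$, independent of $\Lambda$, with the following property. For every $\Lambda\ge4$ there is $\delta_\Lambda>0$ such that, if $\lambda$, $\varepsilon/\lambda$ and $I=I(P,\lambda)$ are at most $\delta_\Lambda$, then*
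$$E(P,\Lambda\lambda)\le C_\eta\Lambda^{\alpha+1-n}I\tag{5.1}$$
*with $\alpha=1+C_*\eta$. If also $I\le\delta_\Lambda(\varepsilon/\lambda)^{n-1}$, then (5.1) holds with $\alpha=C_*\eta$.*

*Proof.* We work in the coordinates given by $A_{P,\lambda}$. Thus $z_j$ now denotes $\lambda^{-1}z_j\circ A_{P,\lambda}$, and $a,b$ are computed with $\tilde\varepsilon$. In particular, $|\Box z_j|\le C\lambda^2|z_j|$.

Let $\tilde q_r$ equal $|a-b\nabla z_j|^2+\lambda^2z_j^2b^2$ on $\{|z_j|<\delta r\}$, and $|a|^2+b^2$ elsewhere. By scaling,
$$I\approx\int_{2\le t\le3,\ |x|\le20\Lambda}\tilde q_1,\qquad\Lambda^nE(P,\Lambda\lambda)\approx\int_{\Lambda R^+}\tilde q_\Lambda.$$
Below, $C$ may depend on $\eta$ but not on $\Lambda$.

**Step 1.** (Construction of the current.) Choose a smooth odd function $V$ with $0\le V'\le1+2\eta$ and $V=1$ on $[1-\eta,\infty)$. Then $|V(s)-s|\le2\eta$ for $|s|\le1$. Put
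$$y=\frac{x_1}t,\qquad v=c_PV(y/c_P),\qquad\gamma=(1-v^2)^{-1/2},\qquad X_0=\gamma(\partial_t+v\partial_{x_1}).$$
The support of $\nabla X_0$ lies in $\{|y|\le(1-\eta)c_P\}\subset\mathcal W$, and $X_0\ell_j=0$ where $|\ell_j|\le8\delta$.

Let $\chi_j$ be a cutoff function of $\ell_j$, equal to $1$ for $|\ell_j|\le6\delta$ and to $0$ for $|\ell_j|\ge8\delta$. Set
$$X=X_0-\sum_j\chi_j\,(X_0z_j)\nabla z_j.$$
Then $Xz_j=0$ where $|\ell_j|\le6\delta$. By (2.3), $\|X-X_0\|_{C^1}\le C_\Lambda\lambda$ on the bounded region that we use.

Let $\psi=\psi_0\psi_1$, where
$$\psi_0(z)=1-\lambda^2z^2-\Lambda^{-2}(|z|-\delta)_+^2$$
and $\psi_1$ is a cutoff equal to $1$ for $|z|\le3\delta$ and to $0$ for $|z|\ge4\delta$. Take $\xi,p,Q,J$ as in Lemma 3.3. By Lemma 3.1,
$$J^0\le C\tilde q_1,\qquad\text{and}\qquad\tilde q_\Lambda\le CJ^0\ \text{ on }\Lambda R^+.\tag{5.2}$$

Let $g_1=\sum_j(\psi_0\psi_1')(z_j)$. For $\lambda\le\Lambda^{-1}$ and $|z_j|\le4\delta$, both $|\psi_0'(z_j)|$ and $|\Box z_j|$ are at most $C\Lambda^{-1}\sqrt{1-\psi(z_j)}$. On the support of $\nabla X_0$ we have $Q=\mathcal T$ and $X=X_0$. For small $\lambda$, identity (3.4) therefore gives
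$$\big|\operatorname{div}J+\mathcal T:\nabla X_0-g_1X\Phi\big|\le B\Lambda^{-1}J^0,\tag{5.3}$$
with $B$ independent of $\Lambda$.

**Step 2.** (A rough bound.) Where $\min_j|z_j|\ge3\delta/2$, we have
$$|a|^2+b^2\le C_\Lambda J^0.\tag{5.4}$$
Hence (5.3) gives $|\operatorname{div}J|\le C_\Lambda J^0$. Choose a time in $[2,3]$ at which $\int_{|x|\le20\Lambda}J^0dx\le CI$. Since $J$ is causal, Gronwall's lemma in truncated light cones, forward and backward from that time, yields
$$\sup_t\int_{D_t}J^0\,dx\le C_\Lambda I,\qquad D=\{t\ge2,\ t+|x|\le18\Lambda\},\tag{5.5}$$
where $D_t$ is the time slice of $D$.

**Step 3.** (Estimate in the wedge.) Let $\mathsf L=\frac12(\langle a,a\rangle+b^2)$ and $m=b^2+\sum_{i\ge2}(a^i)^2$. Differentiating $X_0$ gives $\mathcal T:\nabla X_0=t^{-1}\gamma^3V'\,\Pi$, where
$$\begin{aligned}\Pi&=(a^1-ya^0)(a^1-va^0)-(1-yv)\mathsf L\\&=\tfrac12(1+yv)\big((a^0)^2+(a^1)^2\big)-(y+v)a^0a^1-\tfrac12(1-yv)m.\end{aligned}$$
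On the support of $V'$ we have $|y-v|\le2\eta$, $1+yv\ge|y+v|$ and $J^0\ge\gamma m/2$.

The second expression for $\Pi$ shows that
$$-\mathcal T:\nabla X_0\le t^{-1}V'\gamma^2(1-yv)J^0\le(1+C_*\eta)\,t^{-1}J^0.$$
The product in the first expression is at least $-\eta^2(a^0)^2$. Hence also
$$-\mathcal T:\nabla X_0\le C_*\eta\,t^{-1}J^0+t^{-1}\gamma^3V'(1-yv)\mathsf L.$$
In the two cases of the proposition we thus have
$$\operatorname{div}J\le\Big(\frac\alpha t+\frac B\Lambda\Big)J^0+g_1X\Phi+g_2\mathsf L,\tag{5.6}$$
with $g_2=0$ in the first case and $g_2=t^{-1}\gamma^3V'(1-yv)$ in the second.

**Step 4.** (Conclusion.) Let $\vartheta$ increase smoothly from $0$ to $1$ on $[\frac94,3]$, and let $\omega$ decrease smoothly from $1$ to $0$ on $[15,16]$. The function
$$\Theta=\vartheta(t)\,\omega\Big(\frac{t+\sqrt{1+|x|^2}}\Lambda\Big)\,t^{-\alpha}e^{-(B+1)t/\Lambda}$$
has compact support in the interior of $D$, and $\Theta\ge c\Lambda^{-\alpha}$ on $\Lambda R^+$. The derivative of $\omega$ along $J$ is nonpositive, since $J$ is causal. From $\int\operatorname{div}(\Theta J)=0$, (5.2) and (5.6) we obtain
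$$\frac1\Lambda\int\Theta J^0\le CI+\Big|\int\Theta g_1X\Phi\Big|+\Big|\int\Theta g_2\mathsf L\Big|.\tag{5.7}$$

The function $\Theta g_1$ is compactly supported in the four disjoint convex sets $\Omega=\operatorname{int}D\cap\{2\delta<\pm\ell_j<5\delta\}$. By (5.4) and (5.5), $\int_\Omega(|a|^2+b^2)\le C_\Lambda I$. We integrate by parts and apply Lemma 3.4 in each $\Omega$:
$$\Big|\int_\Omega\Theta g_1X\Phi\Big|=\Big|\int_\Omega(\Phi-k)\operatorname{div}(\Theta g_1X)\Big|\le C_\Lambda(\tilde\varepsilon+I^{1/n})I.$$

In the second case, we apply Lemma 3.5 to the convex set
$$\{t\ge\tfrac94,\ t+|x|\le16\Lambda,\ |x_1|\le(1-\eta)c_Pt\}.$$
Its $\tilde\varepsilon$-neighborhood lies in $D\cap\mathcal W$, where $\xi=0$. By (5.5) we may take $\tau=C_\Lambda\delta_\Lambda$. The last term of (5.7) is then at most $C_\Lambda(\tilde\varepsilon+\delta_\Lambda^{1/n})I$.

For small $\delta_\Lambda$, both error terms in (5.7) are at most $I$. With (5.2), this gives $\int_{\Lambda R^+}\tilde q_\Lambda\le C\Lambda^{1+\alpha}I$, which is (5.1). ∎

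### 5.2. Iteration over the scales

Let $R^0=\{-1\le t\le3,\ |x_1|\ge7,\ |x|\le20\Lambda\}$.

**Proposition 5.2.** *For every $\beta\in(0,\frac1{10})$, one can choose $\eta,\Lambda,\kappa,\lambda_*>0$ such that*
$$\lambda^{-n}\int_{A_{P,\lambda}(R^-\cup R^0\cup R^+)}q_\lambda\le C\varepsilon^{\mu_n-6\beta}$$
*for all $P\in S\cap B(P_0,r_0)$ and $\varepsilon^{1-\kappa}\le\lambda\le\lambda_*$.*

*Proof.* Choose $\eta$ with $(C_*+1)\eta\le\beta$. We will take $\Lambda$ large, and then $\lambda_*$ small.

**Step 1.** (The regions $R^-$ and $R^0$.) The quantity $b$ is a Lipschitz function of $u$. In rescaled variables, adding $\phi$ to a function therefore changes its excess density $\tilde q$ into at most
$$2\tilde q+C(\tilde\varepsilon|\nabla\phi|^2+\tilde\varepsilon^{-1}\phi^2).\tag{5.8}$$
By (2.1) and $H'=\sqrt{2(1-\cos H)}$, the rescaled excess of $U$ on $R^-$ is $O(\varepsilon^2)$. By (4.2) and (5.8), the same holds for $u$.

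On $\{-2\le t\le-1,\ |x_1|\ge2,\ |x|\le20\Lambda+5\}$, the rescaled function $U$ has exponentially small energy. Hence the rescaled energy of $u$ there is $O(\varepsilon^3)$. Every time slice of this set contains $R^0$ in its domain of dependence. The usual energy inequality gives
$$\lambda^{-n}\int_{A_{P,\lambda}(R^0)}q_\lambda\le\varepsilon^2.\tag{5.9}$$
These bounds hold for all $P\in S_0$.

**Step 2.** (The initial scales.) Let $\varepsilon^{1-\kappa}\le\lambda\le\varepsilon^{1-2\kappa}$, and consider $G_P(\cdot/\tilde\varepsilon)$ on $R^+$. By Lemma 2.3, the vector $a-b\nabla\ell_j$ is exponentially small in the $j$-th zone, and the energy is exponentially small outside the zones. By (2.3), its rescaled excess is $O(\lambda^2)$. Proposition 4.3 and (5.8) now give, for $\kappa$ small enough,
$$\varepsilon^2+E(P,\lambda)\le\varepsilon^{2-\beta}\qquad(P\in S_0).\tag{5.10}$$

**Step 3.** (Induction.) For small $\lambda$, the set $A_{P,\lambda}(\{2\le t\le3,\ |x_1|\le7,\ |x|\le20\Lambda\})$ is covered by $C\Lambda^{n-1}$ sets $A_{P',\lambda}(R^+)$, with $P'\in S$ and $|P'-P|\le C_2\Lambda\lambda$. Indeed, the rescaled set $S$ is $O_\Lambda(\lambda)$-close to $\{t=x_1=0\}$, and $L_{P'}=L_P+O_\Lambda(\lambda)$. Define
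$$\mathcal M(\lambda)=\varepsilon^2+\sup\{E(P,\lambda):\ P\in S\cap B(P_0,2r_0-2C_2\lambda)\}.$$
The covering and (5.9) give $I(P,\lambda)\le C\Lambda^{n-1}\mathcal M(\lambda)$ for every $P$ that enters the definition of $\mathcal M(\Lambda\lambda)$.

Fix $\Lambda$ so large that $\Lambda^\eta$ absorbs the constants in this bound and in (5.1). Proposition 5.1 then gives
$$\begin{aligned}\mathcal M(\Lambda\lambda)&\le\Lambda^{1+\beta}\mathcal M(\lambda)&&\text{if }\mathcal M(\lambda)\le\varepsilon^\beta,\\ \mathcal M(\Lambda\lambda)&\le\Lambda^{\beta}\mathcal M(\lambda)&&\text{if }\mathcal M(\lambda)\le\varepsilon^\beta(\varepsilon/\lambda)^{n-1}.\end{aligned}$$

Every scale in the statement is a power of $\Lambda$ times one of the scales in Step 2. Define $\lambda_1\ge\varepsilon$ by $(\varepsilon/\lambda_1)^{n-1}=\varepsilon^{2-3\beta}$. Starting from (5.10), the second inequality gives by induction
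$$\mathcal M(\lambda)\le\varepsilon^{2-\beta}(\lambda/\varepsilon)^\beta\le\varepsilon^{2-2\beta}\qquad\text{for }\lambda\le\min(\Lambda\lambda_1,\lambda_*).$$
If larger scales remain, the first inequality gives for them
$$\mathcal M(\lambda)\le\varepsilon^{2-2\beta}(\lambda/\lambda_1)^{1+\beta}\le\varepsilon^{2-3\beta}\lambda_1^{-1}\le\varepsilon^{\frac{n+1}{n-1}-6\beta}.$$
This stays below $\varepsilon^\beta$, so the induction continues up to $\lambda_*$. Taking $2C_2\lambda_*\le r_0$ completes the proof. ∎

### 5.3. Proof of Theorem 1.3

Assertion (4) follows from Proposition 4.3 with small $\kappa$, because rescaling by $\tilde\varepsilon$ costs only a factor $\varepsilon^{-C\kappa}$. We prove the other assertions in three steps.

**Step 1.** (Proof of (3).) It suffices to consider small $r$. Apply Lemma 3.3 on $\{\rho>r\}$ with
$$X=X_*,\qquad\psi(z)=(1-z^2)\chi(3z/r).$$
Its hypotheses follow from (3.1). By (1.3), $|\operatorname{div}\xi|\le C_r\sqrt{1-\langle\xi,\xi\rangle}$. Hence $|\operatorname{div}J|\le C_rJ^0$.

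Consider the compact set $\mathcal A=\{r\le\rho\le2r,\ 0\le t\le T_0\}$. By the tubular neighborhood theorem for $S$, each of its points has the form $A_{P,\lambda}(t,x_1,0)$, with
$$P\in S\cap\{t\le T_1\},\qquad0<\lambda\le\lambda_*,\qquad\max(|t|/2,|x_1|/8)=1.$$
Such a point is interior to $A_{P,\lambda}(R^-\cup R^0\cup R^+)$. Finitely many of these sets, independent of $\varepsilon$, cover $\mathcal A$, and $J^0\le Cq_\lambda$ on the part of $\mathcal A$ in each of them. Proposition 5.2 gives $\int_{\mathcal A}J^0\le C\varepsilon^{\mu_n-6\beta}$.

At $t=0$, (1.2) and (2.1) give $\int J^0dx\le C\varepsilon^2$. Multiply $J$ by a Lipschitz function of $\rho$ that vanishes for $\rho\le r$ and equals $1$ for $\rho\ge2r$. Gronwall's lemma yields
$$\sup_{0\le t\le T_0}\int_{\{\rho\ge2r\}}\Big(|a-b\xi|^2+(1-\langle\xi,\xi\rangle)b^2\Big)dx\le C\varepsilon^{\mu_n-6\beta}.\tag{5.11}$$
The integrand dominates $c\min(z_1^2,z_2^2)e_\varepsilon$. Since $\beta$ and $r$ are arbitrarily small, (3) follows.

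**Step 2.** (Structure of the limit.) The total energy is bounded, and $|\nabla\Phi|\le e_\varepsilon$. Along a subsequence, $\Phi\to\Phi_*$ in $C([0,T_0];L^1_{loc})$, while $b^2\rightharpoonup\mathsf m$ and $\mathcal T_\varepsilon\rightharpoonup\mathcal T_*$ as measures.

Away from $S$, (5.11) shows that $\mathsf m$ is carried by the walls, and that near $\Gamma_j$
$$\nabla\Phi_*=\nu_j\mathsf m,\qquad\mathcal T_*=(\nu_j\otimes\nu_j-\mathsf g)\mathsf m.$$
Thus $\Phi_*$ is locally constant off the walls. Moreover, $\mathsf m=m_j\,dA_j$ on $\Gamma_j\setminus S$, where the jump $m_j$ of $\Phi_*$ is locally constant.

The measure $\mathcal T_*$ gives no mass to $S$. Indeed, by Lemma 4.2, $S$ lies locally in a uniformly spacelike graph $t=f(x)$. The energy flux through every time translate of this graph is bounded, so $\int_{|t-f|<h}e_\varepsilon\le Ch$. Therefore
$$\mathcal T_*=\sum_jm_j(\nu_j\otimes\nu_j-\mathsf g)\,dA_j.$$

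**Step 3.** (The outgoing multiplicities.) Near a point of $S$, let $[m_j]$ be the value of $m_j$ after $S$ minus its value before $S$. Test $\operatorname{div}\mathcal T_*=0$ with a vector field, and integrate by parts on each half of each wall. The interior terms vanish by minimality. The boundary terms give
$$[m_1]\mathbf e_1+[m_2]\mathbf e_2=0.$$
Since $\mathbf e_1$ and $\mathbf e_2$ are linearly independent, $[m_1]=[m_2]=0$.

Every component of a wall reaches $t=0$, where $\Phi_*=8(\mathbf 1_{O_1}+\mathbf 1_{O_2})$. Hence $m_1=m_2=8$ and $\Phi_*=8(\mathbf 1_{O_1}+\mathbf 1_{O_2})$ throughout. The limits are unique, so the whole family converges. This proves (2). Assertion (1) follows from
$$|u-2\pi k|\le C\big(|\Phi-8k|+|\Phi-8k|^{1/2}\big),\qquad k\in\mathbb Z.\qquad∎$$

## Appendix A. Complementary information

*Proof of Lemma 2.3.* By (H1), the number
$$d=\frac{\langle\nu_1,\nu_2\rangle-1}{\langle\nu_1,\nu_2\rangle+1}$$
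is positive. For constants $\theta_j$ and $E_j=e^{\ell_j+\theta_j}$, Hirota's formula [10] states that
$$G_P=4\arg\big(1-dE_1E_2+i(E_1+E_2)\big)\in(0,4\pi)$$
solves $\Box G+\sin G=0$. The complex number in this formula equals $(1+iE_1)+iE_2(1+idE_1)$. Factoring out the dominant summand gives, for $\ell_2\ne0$,
$$G_P=2\pi\mathbf 1_{\ell_2>0}+H\big(\ell_1+\theta_1+\mathbf 1_{\ell_2>0}\log d\big)+O(e^{-|\ell_2|})\quad\text{in }C^1.$$

On each of the two quadrants $\{\pm t>0,\ |\ell_2|\ge|\ell_1|\}$, the function $\ell_2$ has constant sign and $|\ell_2|\ge c|t|$. The shift of $\ell_1$ is therefore a constant $\theta_1^\pm$ there. Up to $O(e^{-c|t|})$, we may replace $2\pi\mathbf 1_{\ell_2>0}$ by any fixed translate of $H(\ell_2)$. The other two quadrants are treated by exchanging the indices. Finally, choose $\theta_j\in\{0,-\log d\}$ so that $\theta_j^-=0$. ∎

*Proof of Corollary 1.4.* At time $t_0$ the spatial slices of the walls are tangent at every point of contact, since a transversal intersection would persist to earlier times. Let $v_1\ne v_2$ be their velocities along a common spatial unit normal. Then
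$$|\langle\nu_1,\nu_2\rangle|=\frac{1-v_1v_2}{\sqrt{(1-v_1^2)(1-v_2^2)}}>1.$$
By compactness, (H1) holds on $[0,T']$ for $T'>t_0$ close to $t_0$.

Suppose that (H2) failed along a sequence $T'\downarrow t_0$. We would obtain pairs of distinct points of $\Gamma_1\cap\Gamma_2$ with $|x-x'|\le|t-t'|\to0$. A subsequence of their normalized chords would converge to a causal tangent vector of $\Gamma_1\cap\Gamma_2$ at a point of contact. This contradicts (H1). Hence Theorem 1.3 applies with $T'$ in place of $T$ and any $T_0\in(t_0,T')$. ∎
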